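\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\cc{\mathbb C}\def\rr{\mathbb R}\def\pp{\mathbb P}\def\uu{\mathbb U}
\def\gg{\mathfrak g}\def\mcd{\mathcal D}\def\mco{\mathcal O}\def\mcz{\mathcal Z}
\def\la{\lambda}\def\var{\varepsilon}\def\Gr{\mathrm{Gr}}\def\Gal{\mathrm{Gal}}
\def\Nm{\mathrm{Nm}}\def\II{\mathrm{II}}

\title{Ivrii's conjecture in every dimension and relations between billiard reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Ivrii's conjecture: in every Euclidean domain with piecewise $C^\infty$ boundary, of any dimension, the periodic billiard orbits form a set of measure zero. Hence Weyl's two-term asymptotic formula holds in every smooth bounded domain. We also prove Plakhov's Invisibility Conjecture. These results follow from a description of all relations between reflections in curved mirrors. The relations are generated by cancellations and by two kinds of commutation: of confocal quadrics, and of a cone with a hypersurface of revolution. No assumption on convexity or curvature is made.
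\end{abstract}
\tableofcontents

\section{Introduction}

In 1980 V.~Ivrii \cite{Iv} proved the two-term eigenvalue asymptotics predicted by H.~Weyl \cite{We}, under the assumption that {\it the periodic billiard orbits have measure zero}. He conjectured that this assumption holds in every smooth Euclidean domain.

The conjecture was known for period three \cite{Ry,St,Wo,Vo,BZ} and, in the plane, for period four \cite{GK}. For all periods it was known in special classes, such as convex analytic domains (see \cite{SV}) and generic domains \cite{PS}. The recent survey \cite{Kr} lists Weyl's conjecture as open. The analogous statement for projective billiards is false \cite{Fi,Go}.

A.~Glutsyuk proposed to complexify the problem and to classify the collections of mirrors that have an open set of periodic orbits. He did this for four planar mirrors \cite{G1,G2}, and deduced the planar case of Plakhov's Invisibility Conjecture \cite[conjecture 8.2]{Pl} with four reflections. We carry out this program for any number of real mirrors in any dimension $n\geq2$.

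\subsection{Main results}

\begin{theorem}\label{main}
Let $S_1,\dots,S_k\subset\rr^n$ be $C^\infty$ hypersurfaces, $k\geq1$. The oriented lines that are sent to themselves by consecutive transversal billiard reflections in $S_1,\dots,S_k$ form a set of measure zero.
\end{theorem}

\begin{corollary}\label{cor}
1) In every domain in $\rr^n$ with piecewise $C^\infty$ boundary the periodic billiard orbits have measure zero.

2) For every body with piecewise $C^\infty$ mirror boundary the rays of invisibility have measure zero.

3) Let $\Omega\subset\rr^n$ be a bounded domain with $C^\infty$ boundary, and let $\omega_j$ be the volume of the unit $j$-ball. The number of Dirichlet ($-$) or Neumann ($+$) eigenvalues below $\la^2$ is
$$\frac{\omega_n|\Omega|}{(2\pi)^n}\la^n\mp\frac{\omega_{n-1}|\partial\Omega|}{4(2\pi)^{n-1}}\la^{n-1}+o(\la^{n-1}).$$
\end{corollary}

For a non-flat mirror $S$ let $W(S)$ be the linear span of the affine functions defining its tangent hyperplanes. Let $\gg(S)$ be the algebra of Killing fields tangent to $S$. We identify $\xi\wedge\eta$ with the Killing field $\xi\nabla\eta-\eta\nabla\xi$.

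\begin{definition}\label{comm}
Two non-flat mirrors $S$, $S'$ {\it commute} if they are distinct confocal quadrics, or $\wedge^2W(S)\subset\gg(S')$, or $\wedge^2W(S')\subset\gg(S)$.
\end{definition}

The inclusion $\wedge^2W(S)\subset\gg(S')$ says that $S$ is a cone or a cylinder, and that $S'$ is invariant under the connected group of motions fixing its vertex subspace. A cone and a sphere centered at its vertex give an example. Two consecutive reflections in commuting mirrors can be {\it exchanged}. Two consecutive reflections at the same point can be {\it cancelled}. Precise definitions are in Subsection 2.2.

\begin{theorem}\label{rel}
Consider a chain of reflections in real non-flat mirrors, given by analytic or formal germs. If it acts on lines as an isometry, then exchanges and cancellations reduce it to the empty chain.
\end{theorem}

Flat mirrors are removed by unfolding. For the relations between them see \cite{Vi}.

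\subsection{The plan of the proof}

A chain is {\it reduced} if no exchanges lead to a cancellation. We show that in a reduced chain each reflection point is as free as possible over the field generated by the previous ones. An algebraic point has a full symmetric Galois group, and a point of a transcendental mirror is transcendental. This is Theorem \ref{galois}, proved by induction on the length.

Step 1 (Section 3). A drop of a Galois group gives a coincidence of two discriminants modulo squares. This forces the tangent lines of one mirror $S$ to have a finite orbit under reflections in another mirror $S'$. If $S'$ is not a quadric, we deduce that $S$ and $S'$ commute. This is a relative of Berger's theorem on caustics \cite{Be,G3}. Its planar case is the theorem of Bialy, Mironov and Glutsyuk on polynomial integrals \cite{BM,G4}.

Step 2 (Section 4). Repeated reflections in a quadric do not branch, so they are treated as one block.

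Step 3 (Section 5). A dependence between two transcendental mirrors is converted into a coincidence of discriminants for an auxiliary algebraic mirror.

Step 4 (Sections 6 and 7). We run the induction, and apply Theorem \ref{rel} to Taylor series at a density point. The passage to infinite jets is standard in this subject, cf.\ \cite{SV,GK}.

\section{Preliminaries}

\subsection{Lines and mirrors}

Set $m=n-1$, $V=\cc^{n+1}$ and $\cc^n=\{z_0=1\}\subset\pp^n$. Elements of $V^*$ are affine functions and represent hyperplanes. Let $q:V^*\to V$ be the gradient map, and $\xi\cdot\eta=\eta(q\xi)$. A hyperplane is {\it isotropic} if $\xi\cdot\xi=0$. Otherwise it defines the reflection $\rho_\xi z=z-2\xi(z)q\xi/\xi\cdot\xi$.

Let $\Gr$ be the Grassmannian of lines. The variety $X$ of oriented lines $x\wedge v$, $v\cdot v=1$, is an \'etale double cover of its non-isotropic part. Reflections preserve the form $\omega=dv\wedge dx$ on $X$.

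A {\it mirror} $S$ is an irreducible complex hypersurface, algebraic or a germ, whose general tangent hyperplane is non-isotropic. Until Section 7 all mirrors are non-flat. We write $S^*$ for the dual variety, and call the rank of the second fundamental form $\II$ the {\it rank} of $S$.

Put $W=W(S)$ and let $x\mapsto\bar x$ be the projection to $\pp(W^*)$. Then $S$ is the cone over a hypersurface $\bar S\subset\pp(W^*)$, and $\dim W\geq3$. The algebra $\gg(S)$ preserves $W$, and reflection in $S$ conserves the momenta of its elements. {\it No mirror commutes with itself}, since $\xi((\xi\wedge\eta)x)=-\eta(x)\,\xi\cdot\xi$ for the tangent hyperplane $\xi$ at $x$.

We call $S$ {\it real} if $W(S)$ is defined over $\rr$, and so is $S$ when it is algebraic. The scalar product on $W(S)$ then has corank at most one.

Let $Q=\{B(x,x)=0\}$ be a quadric, $\operatorname{rk}B\geq3$. Put
$$A=qB,\qquad B_\la=B(1-\la A)^{-1},\qquad \Delta_\la=B_\la(x,v)^2-B_\la(x,x)B_\la(v,v).$$
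The forms $B_\la$ define the confocal quadrics $Q_\la$. Their dual forms on $W(Q)$ are $b-\la q$, where $b=B^{-1}$. A root $a_\la=\sqrt{\Delta_\la}$ selects the point $x\in\ell\cap Q_\la$ with $B_\la(x,v)=a_\la$. Let $\sigma_\la$ be the map that reflects $\ell$ at this point and keeps all the $a_\mu$. We use two classical facts, see \cite{Ta,DR}.

{\bf (Q1)} The functions $\Delta_\mu$ Poisson commute and are preserved by $\sigma_\la$. The maps $\sigma_\la$ commute.

{\bf (Q2)} Near a general tangent line of $Q$, the map $\sigma_0$ is the time-one map of a constant multiple of the Hamiltonian $\int_r^0\sqrt{\Delta_\la}\,d\la$. Here $r$ is the root of $\Delta_\la$ near $0$.

For ellipsoids (Q2) is Jacobi's separation of variables: the momentum conjugate to an elliptic coordinate $\la$ is $\pm a_\la/2$. Both facts are analytic identities in $B$, so they hold for all quadrics.

\subsection{Chains and exchanges}

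Let $\uu$ be the algebraic closure of the fraction field of $\cc[[t_1,\dots,t_{2m}]]$, and $\mathcal T$ the $\uu$-span of the derivations $\partial/\partial t_i$. A bar over a subfield denotes algebraic closure.

A {\it ray} is a point $\ell\in X(\uu)$ with invertible Jacobian. Its coordinates give a basis $\partial/\partial\ell_i$ of $\mathcal T$. A field $L\supset\cc(\ell)$ stable under this basis is called {\it differential}.

A {\it mirror point} is a point $x\in\uu^n$ whose Jacobian has rank $m$ and spans a non-isotropic hyperplane $\xi$ through $x$. We write $\rho_x=\rho_\xi$. One coordinate of $x$ is a function of the others. Let $F_x$ be the field generated over $\cc$ by $x$ and all derivatives of this function. It is killed by the kernel $\mcd_x\subset\mathcal T$ of the Jacobian.

The spaces $W$ and $\gg$ of a mirror point are defined as for germs. If $x$ lies on an algebraic hypersurface over $\cc$, that hypersurface is its mirror. Otherwise we call $x$ and its mirror {\it transcendental}. We denote by $\alpha_x$ the K\"ahler differential $\xi(dx)$ over $\cc$. It vanishes exactly in the algebraic case.

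A {\it chain} $c=(\ell_0,x_1,\ell_1,\dots,x_k,\ell_k)$ consists of rays and mirror points with $x_j\in\ell_{j-1}$ and $\ell_j=\rho_{x_j}\ell_{j-1}$. The triples $(\ell_{j-1},x_j,\ell_j)$ are its {\it edges}. Let $K(c)$ be the differential field generated by the rays and the fields $F_{x_j}$. The {\it transport} of $c$ is the map $\rho_{x_k}\cdots\rho_{x_1}:\ell_0\to\ell_k$.

\begin{lemma}[exchange]\label{exch}
Let $(\ell_0,x,\ell_1,x',\ell_2)$ be a chain on commuting real mirrors $S$, $S'$. There is a chain $(\ell_0,y',\ell_1',y,\ell_2)$ with the same field and transport. The point $y$ has the same $W$ and $\gg$ as $x$, the same mirror if $S$ is algebraic, and $\alpha_y$ is proportional to $\alpha_x$. The same holds for $y'$ and $x'$.
\end{lemma}

\begin{proof}
For confocal quadrics apply (Q1). The two transports differ by the signed perimeter of the quadrilateral. It is constant by Fermat's principle, and it vanishes when $\ell_0$ touches $S$.

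Otherwise, reversing the chain if necessary, let $\wedge^2W\subset\gg(S')$, where $W=W(S)$. By conservation of momenta, $\ell_1$ and $\ell_2$ have the same image in $\pp(W^*)$. Take $y\in\ell_2$ with $\bar y=\bar x$. This point is finite: either $1\in W$, or the infinite point of $\ell_2$ has a general image. It is a mirror point with the same tangent hyperplane $\xi$ as $x$.

Put $y'=\rho_\xi x'$. The form $\rho_\xi^{-1}d\rho_\xi$ takes values in $\wedge^2W$. So $y'$ is a mirror point with tangent hyperplane $\rho_\xi\xi'$, and $\alpha_{y'}=\alpha_{x'}$. Hence $\rho_y\rho_{y'}=\rho_{x'}\rho_x$.

Choose a non-isotropic $\eta\in W\otimes\uu$ with $\eta(x')=0$. The inclusion $\wedge^2W\subset\gg(S')$ gives $\eta\cdot\xi'=0$. So $\rho_\xi$ acts on $(x',\xi')$ as $\rho_\xi\rho_\eta$ does, and the latter lies in the connected group with Lie algebra $\wedge^2W$. This group preserves $W(S')$, $\gg(S')$, and $S'$ if it is algebraic. The construction is reversible, which gives the remaining assertions.
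\end{proof}

A {\it cancellation} deletes two consecutive edges with the same point. A chain is {\it reduced} if no sequence of exchanges makes a cancellation possible. Subchains and reversals of reduced chains are reduced.

An edge, or its mirror, is {\it front} if the mirror commutes with the mirrors of all preceding edges. A front edge can be moved to the beginning without changing the later edges. Distinct front mirrors commute.

\subsection{Tangency divisors and discriminants}

For an algebraic mirror $\Sigma$ let $Y_\Sigma\subset\Gr$ be the divisor of tangent lines. For an irreducible $\Sigma\subset\pp^n$ of codimension two let $Y_\Sigma$ be the divisor of lines meeting it. We call both {\it tangency divisors}. The conormal of $Y_\Sigma$ at a general line $\ell$ is $\xi\otimes y$, where $y\in\ell$ is the point of contact and $\xi\supset\ell$ is tangent to $\Sigma$ at $y$. In particular $Y_\Sigma$ determines $\Sigma$.

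We write $f\equiv g$ in a field if $f/g$ is a nonzero square there. The {\it odd locus} of a function on $X$ is the image in $\Gr$ of the divisors on which it has odd order.

Let $D_S(\ell)$ be the discriminant of the equation of an algebraic mirror $S$ restricted to $\ell$. Its odd locus consists of $Y_S$ and of divisors $Y_\Sigma$ with $\operatorname{codim}\Sigma=2$. The Galois group of $\ell\cap S$ over $\cc(\ell)$ is the full symmetric group: this is classical over $\Gr$, and $X\to\Gr$ is unramified along $Y_S$.

\begin{lemma}\label{transp}
Let an algebraic mirror $S$ commute with the real mirror $S'$ of an edge $(\ell,x,\ell')$. Then there is a bijection $\ell\cap S\to\ell'\cap S$ defined over the field of the edge. In particular $D_S(\ell)\equiv D_S(\ell')$ in this field.
\end{lemma}

\begin{proof}
For confocal quadrics use (Q1). If $\wedge^2W(S)\subset\gg(S')$, the two lines have the same image in $\pp(W(S)^*)$. If $\wedge^2W(S')\subset\gg(S)$, then $\rho_x$ preserves $S$, as in the previous proof.
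\end{proof}

\subsection{Three known theorems}

{\bf Fubini's theorem} \cite[theorem 1.1]{LR}. {\it Let an analytic hypersurface have rank at least two. If every asymptotic line at a general point meets it with multiplicity at least four, then it is a quadric.}

{\bf Glutsyuk's theorem} \cite{G4}. {\it Let $\mathbb I\subset\pp^2$ be a regular conic or a pair of distinct lines. Let $\gamma\neq\mathbb I$ be an irreducible algebraic curve other than a line, and $G$ a non-constant rational function with poles in $\mathbb I$. Suppose that for general $\xi\in\gamma$ the restriction of $G$ to $T_\xi\gamma$ is invariant under the involution that fixes $\xi$ and permutes $T_\xi\gamma\cap\mathbb I$. Then $\gamma$ is a conic.}

{\bf Ritt's theorem of zeros}, see \cite{PPR}. {\it If a system of algebraic partial differential equations over $\cc$, with an inequation, has a solution in a differential field, then it has an analytic solution.}

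\section{Reflection in a mirror that is not a quadric}

In this section $S'$ is an algebraic or analytic mirror, not a quadric, and $W'=W(S')$ is real. Let $I=\{(x,\ell):x\in S'\cap\ell\}$. Let $\rho$ be the reflection acting on $I$, and $\Gamma\subset I$ the hypersurface of tangent lines. Off $\Gamma$ the map $I\to\Gr$ is \'etale. We write $\xi'$ for the tangent hyperplane at $x\in S'$, and $Y_x$ for the cone of lines through $x$ in a divisor $Y$.

A pair of divisors $(Y,Y')$ without isotropic component is {\it reflected} if $\rho_x$ maps $Y_x$ onto $Y'_x$ for general $x\in S'$. A possible component $\xi'$ of these cones is ignored. Two prime divisors are {\it neighbors} if $\rho_x$ maps a component $\neq\xi'$ of the cone of one to a component of the cone of the other. The {\it orbit} of a prime divisor is generated by this relation.

\begin{theorem}\label{berger}
Let $(Y,Y')$ be reflected by $S'$.

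1) If $S'$ is algebraic, then $Y_{S'}$ is not a component of $Y\cup Y'$.

2) If $Y$ is a union of tangency divisors, then every mirror $S$ with $Y_S\subset Y$ commutes with $S'$.
\end{theorem}

Statement 2) also holds for the mirror of a real transcendental mirror point, with cones taken over $F_x$. Indeed, the hypothesis is a system of differential equations. Ritt's theorem gives an analytic solution that has the same $W$ and $\gg$ and is not a quadric.

\subsection{Auxiliary lemmas}

\begin{lemma}\label{planar}
If $W(S)=W'$ has dimension three, then $Y_S\not\subset Y\cup Y'$.
\end{lemma}

\begin{proof}
A general line lies in a unique hyperplane $\eta\in\pp(W')$. The lines through $x$ correspond to the tangent line of the curve $S'^*$ at $\xi'$, and reflection acts there by $\rho_{\xi'}$. If $Y_S\subset Y\cup Y'$, the orbit of $Y_S$ is the pullback of a curve $\{\Phi=0\}\supset S^*$. The function $G=\Phi^2/(\eta\cdot\eta)^{\deg\Phi}$ is non-constant, and it is invariant on each tangent line of $S'^*$. Its derivative at the fixed point vanishes, so $S'^*$ lies in a level curve and is algebraic. By Glutsyuk's theorem $S'$ is a quadric, a contradiction.
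\end{proof}

A point $(x,\ell)\in\Gamma$ is {\it regular} if $\xi'$ is non-isotropic and $\ell$ is not asymptotic. The point $x$ may be at infinity. The next lemma uses formal interpolation near glancing lines, as in \cite{Me}.

\begin{lemma}\label{glance}
Let $\mathcal Y\neq\Gamma$ be a branch, at a regular point of $\Gamma$, of the preimage of a component $Y_0$ of $Y\cup Y'$.

a) The branch $\rho\mathcal Y$ lies over $Y_0$.

b) The branch $\mathcal Y$ does not contain all tangent lines of $S'$ along a hypersurface in $S'$.
\end{lemma}

\begin{proof}
The map $I\to\Gr$ is a fold. Let $\tau$ be its involution and $s$ an equation of $\Gamma$. Both $\tau$ and $\rho$ fix $\Gamma$ pointwise, and $\sigma=\tau\rho=\mathrm{id}+sw+O(s^2)$. Here $w$ is tangent to $\Gamma$ and moves $x$ along $\ell$ with nonzero speed. So $\sigma$ is the time-one map of a formal field $sw+O(s^2)$.

The map $\sigma$ permutes the branches over $Y\cup Y'$. Thus some power of it preserves $\mathcal Y$. Each jet of $\sigma^j$ is polynomial in $j$, so the formal flow preserves $\mathcal Y$. This gives a). It also shows that $\mathcal Y\cap\Gamma$ is $w$-invariant, which gives b).
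\end{proof}

Let $F$ be a reduced equation of $Y\cup Y'$. Its restriction to the lines through $x$ has a $\rho_x$-invariant divisor, so $F^2$ is a first integral. On $I$ write $F=s^eG$, where $s$ is the normal component of $v$ and $G|_\Gamma\not\equiv0$.

Put $\kappa=\II(v,v)$, and let $\dot\kappa$ be its derivative along the geodesic. At the two ends of a short chord of length $l$ one has $2|s|\approx\kappa l+\frac13\dot\kappa l^2$ and $2|s|\approx\kappa l+\frac23\dot\kappa l^2$. So $s^3/\kappa$ is invariant to first order; this is Lazutkin's invariant. Hence $G^3\kappa^e$ is an integral of the geodesic flow of $S'$. An asymptotic geodesic is a straight line, so
\begin{equation}\label{asym}
\text{\parbox{10.5cm}{\it a component of the asymptotic cone on which $G\kappa^e$ vanishes consists of lines contained in $S'$.}}
\end{equation}

\begin{lemma}\label{gener}
If $\rho_{\xi'}(S^*)$ does not depend on $\xi'\in S'^*$, then $\wedge^2W'\subset\gg(S)$.
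\end{lemma}

\begin{proof}
The rotations $\rho_{\xi_1}\rho_{\xi_2}$ with $\xi_i\in S'^*$ preserve $S$. Their angle is non-constant, because the scalar product on $W'$ has rank at least two. For very general $\xi_1,\xi_2$ the rotation has infinite order, so $\xi_1\wedge\xi_2\in\gg(S)$.
\end{proof}

\subsection{Proof of Theorem \ref{berger}}

{\bf Statement 1).} Suppose $Y_{S'}\subset Y\cup Y'$, so that $e>0$. If the rank is at least two, (\ref{asym}) contradicts Fubini's theorem.

Let the rank be one. Then $S'^*$ is a curve, and $Y_{S'}$ consists of the lines lying in tangent hyperplanes. By Lemma \ref{planar}, $\dim W'\geq4$. So $\bar x$ moves when $x$ runs over the ruling with tangent hyperplane $\xi'$. Hence a general $\xi\in S'^*$ passes through a general point $x$ of this ruling and does not contain the ruling. The intersection $\xi\cap\xi'$ contains a non-asymptotic line through $x$. By Lemma \ref{glance} a), $\rho_{\xi'}\xi\in S'^*$. By Lemma \ref{gener}, $S'$ commutes with itself, which is impossible.

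\medskip
{\bf Statement 2).} Put $W=W(S)$. By Statement 1) and Lemma \ref{planar}, $S\neq S'$ and we do not have $W=W'$ of dimension three. In particular $n\geq3$. Let $x\in S'$ be general.

\medskip
{\bf Claim.} {\it Some line of $Y_S$ through $x$ in $\xi'$ is not asymptotic.}

\begin{proof}
Suppose the contrary. These lines form a hypersurface in the space of tangent directions. By (\ref{asym}) and Fubini's theorem they fill a single hyperplane of $\xi'$. So in a general plane $P$ with $x\in P\subset\xi'$, just one line through $x$ belongs to $Y_S$.

Suppose $S\cap\xi'$ has a non-linear component. Then $S\cap P$ has a non-linear component $C$, by Bertini's theorem, and the tangent lines of $C$ belong to $Y_S$. Since $x\notin C$, the line dual to $x$ is tangent to no branch of $C^*$. Therefore it meets $C^*$ in at least two points, a contradiction. So $S\cap\xi'$ is a union of linear spaces of codimension two. Since $\dim W'\geq3$, each of them moves with $\xi'$.

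Suppose $S$ is not a quadric. By Fubini's theorem only one such space passes through a general point of $S$, so they form an irreducible one-parameter family. A general member meets $\xi'$, hence meets another general member, in codimension three. Thus all members contain a fixed subspace of codimension three. Then $\dim W=3$ and $W'=W$, which is excluded.

If $S$ is a quadric, its form has rank at most two on $\xi'$. In rank three this again gives $W'=W$. The only other case is rank four with $S'^*\subset S^*$. Then $S'^*$ is a curve other than a line, and $S'$ is a developable circumscribed about $S$. The two touch along a hypersurface of $S'$. It consists of smooth points of $S'$, since $b(\xi',\ddot\xi')=-b(\dot\xi',\dot\xi')\neq0$. All tangent lines along it lie in $Y_S$, contrary to Lemma \ref{glance} b).
\end{proof}

By the claim and Lemma \ref{glance} a), $Y_S$ is its own neighbor. So it lies in $Y\cap Y'$, and so does its orbit. The orbit therefore consists of tangency divisors $Y_{\Sigma_i}$, with $\Sigma_0=S$. Put $Z_i=\Sigma_i^*$, $Z=Z_0$ and $\mcz=\bigcup Z_i$.

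Each component of the cone $(Y_{\Sigma_i})_x$ is dual to a component of $Z_i\cap x^\perp$. Conversely, let $\xi$ be general in a component of $Z_i\cap x^\perp$, with general contact point $y$. The lines $xy$ sweep a component of the cone, provided that such a line determines $(y,\xi)$ up to finitely many choices. For a hypersurface $\Sigma_i$ this holds because $x\notin\Sigma_i$. In codimension two it fails only if $x\in T_y\Sigma_i$. Each component of $Z_i\cap x^\perp$ sweeps $Z_i$ as $x$ varies, since $S'$ is not flat. It follows that the $Z_i$ have the same dimension, and that
$$\rho_{\xi'}(Z\cap x^\perp)\subset\mcz.$$

{\it Case 1: the point $\bar x\in\pp(W^*)$ is non-constant on the fibers of the Gauss map of $S'$.} For fixed $\xi'$ the sections $Z\cap x^\perp$ sweep $Z$. So $\rho_{\xi'}Z$ is a fixed $Z_i$, and Lemma \ref{gener} applies.

{\it Case 2: $\bar x$ is constant on these fibers, and $W'\not\subset W$.} The map $x\mapsto\bar x$ is a submersion, so $Z\cap x^\perp$ is a general hyperplane section. We show that $\rho_{\xi'}$ maps it into $Z$.

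If $\dim Z\geq2$, the section is irreducible, and this follows from the claim. Let $\dim Z=1$ and $\xi\in Z\cap x^\perp$. Lemma \ref{glance} a) applies unless all lines through $x$ in $\Pi=\xi\cap\xi'$ are asymptotic. In that case $\Pi\subset S'$, by (\ref{asym}). The rank of $S'$ is at least $\dim W-1\geq2$, so its tangent hyperplane rotates along $\Pi$. Thus $\xi$ touches $S'$ along a hyperplane of $\Pi$. All lines in $\xi$ belong to $Y_S$, and we contradict Lemma \ref{glance} b).

Since $\xi'\notin W$, the inclusion $\rho_{\xi'}\xi\in W$ forces $\xi\cdot\xi'=0$. The section spans $W\cap x^\perp$, so this whole subspace is orthogonal to $\xi'$. This means that $\wedge^2W\subset\gg(S')$.

{\it Case 3: $\bar x$ is constant on the fibers, and $W'\subset W$.} We show that this is impossible. Here $\bar S'$ has a nondegenerate Gauss map. So $W'=W$, $\dim W\geq4$, and $S'^*$ is a hypersurface in $\pp(W)$ with tangent hyperplanes $x^\perp$. All $Z_i$ lie in $\pp(W)$. The exception $x\in T_y\Sigma_i$ does not occur, since the Gauss map of a tangent variety is constant on the lines $xy$. Hence $\mcz\cap x^\perp$ is $\rho_{\xi'}$-invariant. It is generically reduced, because $x\notin\Sigma_i$.

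Suppose $\dim Z<\dim S'^*$. If $\rho_{\xi'}$ fixed $Z\cap x^\perp$ pointwise, the function $\xi\cdot\xi'/\xi(x)$ would have no poles on the normalization of $Z$. It would then be constant on $W$, which gives $\xi'\cdot\xi'=0$. So on some component $\eta=\rho_{\xi'}\xi\neq\xi$. The pairs $(\xi,\xi')$ form a family of dimension at least $2\dim Z$, and $(\xi,\eta)$ determines $\xi'$. Therefore we can fix $\eta$ and move $\xi$ freely in $Z$. Differentiating $\xi-\eta=c\,\xi'$ and evaluating at $x$ gives $d\xi(x)=0$. Thus $x\in S$, a contradiction.

So $\mcz=\{\Phi=0\}$ is a hypersurface. The non-constant function $H=\Phi^2/(\eta\cdot\eta)^{\deg\Phi}$ is even in $t$ on each line $\xi'+t\eta$ with $\eta(x)=\eta\cdot\xi'=0$. Hence $H$ is constant on $S'^*$. Locally $H-\mathrm{const}=f^j$, where $f$ is a reduced equation of $S'^*$. Write $f(\xi'+t\eta)=f_2(\eta)t^2+f_3(\eta)t^3+\dots$. Evenness gives $f_3=0$. By Fubini's theorem $S'^*$ is a quadric, and so is $S'$. This contradiction proves Theorem \ref{berger}. \qed

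\subsection{Cubic mirrors}

For a function $f$ on $X$ put $\Nm f(\ell)=\prod_{x\in\ell\cap S'}f(\rho_x\ell)$.

\begin{lemma}\label{flex}
Let $S'$ be a cubic. There is a prime divisor $Y^\dagger$, distinct from $Y_{S'}$ and from $Y_Q$ for every quadric $Q$, with the following property. Its general line meets $S'$ in three distinct points, and the three functions $D_{S'}(\rho_x\ell)$ have orders $1,0,0$ along it. In particular $Y^\dagger$ lies in the odd locus of $\Nm D_{S'}$.
\end{lemma}

\begin{proof}
If the rank is at least two, Fubini's theorem gives a line with triple contact at a general point. If the rank is one, $S'$ is a cone over a plane cubic, since tangent developables of space curves have degree at least four. We then work in that plane, at a smooth flex.

Near the chosen line, the equation of $S'$ restricts to $t^3+\alpha t+\beta$, where $\alpha,\beta$ are among the local coordinates on $\Gr$. On $I$ we use $t$ and $s=3t^2+\alpha$. The discriminant is a unit times $s^2(9t^2-4s)$. Consider arcs with $s\sim rt^2$. On them
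$$\alpha\sim(r-3)t^2,\qquad \beta\sim(2-r)t^3,$$
and the other two roots are asymptotic to $(1+y)t$, where $y^2+3y+r=0$.

Reflection keeps $t$ to leading order, and replaces $r$ by $r'$ with $1/r+1/r'=w/6$. Here $w$ is the order of vanishing of $\xi'\cdot\xi'$ at the flex. For $w=0$ this holds because $\rho$ is a regular involution fixing $\{s=0\}$. In the plane, write a line through the point as $\xi'+u\dot\xi'$. Then $s\sim-6tu$, and reflection gives $1/u+1/u'=-\frac d{dt}\log(\xi'\cdot\xi')$.

Let $Y^\dagger$ be the reflection of the branch $4s=9t^2$. On it $r=18/(3w-8)\notin\{2,3\}$. The number $9-4r$ is not a rational square, because $(3w-12)^2-16$ is not a perfect square. So both values of $y$ are irrational. Comparing the expressions for $\beta/\alpha$, we see that the other two roots have irrational $r$. The same then holds after reflection, so the discriminant does not vanish there.

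Finally, $Y^\dagger$ has a cuspidal branch different from the discriminant. The lines of $Y_Q$ in a general plane form a conic, so $Y^\dagger\neq Y_Q$.
\end{proof}

\section{Reflection in a quadric}

Let $Q$ be a real quadric, $I$ its incidence variety, $\tau$ the interchange of the two intersection points, and $\sigma=\tau\rho$. Write $a=a_0$, and let $\partial$ be the Hamiltonian field of $\Delta_0$. It commutes with $\tau$ and $\rho$. On unoriented lines it is defined up to sign.

\begin{theorem}\label{quad}
Let $D$ be a product of discriminants of distinct algebraic mirrors, $R$ a product of discriminants of real quadrics, and $p\geq1$. Suppose that
$$(D\circ\sigma^p)(D\circ\sigma^{-p})\equiv R\quad\text{in }\cc(\ell,a).$$
Then each mirror of $D$ equals $Q$ or commutes with $Q$.
\end{theorem}

\subsection{Invariant divisors and integrals}

\begin{lemma}\label{q1}
If $S\neq Q$ and $\partial$ is tangent to $Y_S$, then $S$ commutes with $Q$.
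\end{lemma}

\begin{proof}
The characteristic direction of $Y_S$ rotates the line about its contact point $x$ towards the normal $q\xi$. So the hypothesis says that the covector $B(x,q\xi)Bx-B(x,x)Bq\xi$ vanishes on $\xi$. Thus $Bq\xi=\mu\xi+\beta Bx$ for some functions $\mu,\beta$.

If $\mu=0$, then $\eta\cdot\xi=\beta\eta(x)$ for all $\eta\in W(Q)$, and so $\wedge^2W(Q)\subset\gg(S)$. Otherwise $\xi\in W(Q)$ and $(b-\la q)\xi=-\la\beta\bar x$, where $\la=1/\mu$. If $\beta=0$, then $\la$ is constant and $W(S)\subset\ker(b-\la q)$. This gives $\wedge^2W(S)\subset\gg(Q)$.

If $\beta\neq0$, pairing with $\xi$ and $d\xi$ gives $(\xi\cdot\xi)\,d\la=0$. The form $b-\la q$ is nondegenerate, since $S$ is not flat. Hence $S=Q_\la$.
\end{proof}

\begin{lemma}\label{q2}
Every $\sigma$-invariant polynomial $F$ on $X$ satisfies $\partial F=0$.
\end{lemma}

\begin{proof}
The function $F$ is invariant under the formal flow interpolating $\sigma$. By (Q2),
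\begin{equation}\label{abel}
\int_r^0\eta=0,\qquad\text{where }\eta=\frac{\{F,\Delta_\la\}\,d\la}{\sqrt{\Delta_\la}}.
\end{equation}
Up to a constant, $\Delta_\la=\det((b-\la q)|_E)/\det(b-\la q)$, where $E\subset W(Q)$ consists of the hyperplanes containing $\ell$. Since $q$ has corank at most one, $\Delta_\la$ is bounded at $\la=\infty$. Its finite poles are at most double, since the nonzero eigenvalues of $A$ are semisimple.

The finite roots $\la_i$ of $\Delta_\la$ are generically simple, because $\Delta_\la$ is a reduced equation of $Y_{Q_\la}$. They are functionally independent: $d\la_i$ is proportional to $\xi_i\otimes x_i$, and the $\xi_i$ are eigenvectors of the pencil on $E$. So there is an algebraic curve in $X$ along which $r$ varies and the other roots are fixed.

Join $r$ by an arc to any other branch point of $\sqrt{\Delta_\la}$, and move $r$ around that point along the arc. A power of this loop lifts to our curve and preserves $\eta$. It changes the path in (\ref{abel}) by a nonzero multiple of the cycle around the arc. So the period of $\eta$ over this cycle vanishes. Such cycles span the anti-invariant homology of the hyperelliptic curve punctured at the poles of $\eta$. Hence $\eta=dU$ with $U$ odd and rational.

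The form $\eta$ has at most simple poles over finite $\la$, and $U=O(\la)$ at infinity. So $U^2$ is a polynomial of degree at most two. It vanishes at $r$, and by (\ref{abel}) it has a double zero at $0$. Thus $\eta=0$.
\end{proof}

\subsection{Orbits of non-invariant divisors}

We regard prime divisors of $I$ as places of its function field. Let $\nu$ be a divisor over a non-isotropic divisor of $\Gr$, and suppose that $\partial$ is not tangent to it. The same then holds for its images under $\tau$ and $\rho$.

\begin{lemma}\label{q3}
Each place in the $\langle\tau,\rho\rangle$-orbit of $\nu$ is a non-isotropic divisor of $I$, or belongs to a finite set of $\tau$-invariant places.
\end{lemma}

\begin{proof}
The map $\tau$ is regular in codimension one. The map $\rho$ is regular where $\var=B(x,Ax)\neq0$. So consider the divisor $\mu$ of lines through a component $C$ of $\{\var=0\}\subset Q$, and assume that $\partial$ is not tangent to it.

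The field $\partial$ moves the point $x$ in the direction $Ax$, so $Ax\notin T_xC$. This implies $\kappa=B(Ax,Ax)\neq0$. Indeed, if $\kappa=0$ and $Bx$, $BAx$ are independent, these covectors cut out $T_xC$ and kill $Ax$. If they are dependent, then $Ax\in\cc x+\ker B\subset T_xC$. In particular $\var$ is a uniformizer of $\mu$.

The reflected line is $x\wedge y$ with $y=v-2aAx/\var$. Its second intersection point with $Q$ is $x'=x-(\var/\kappa)Ax+O(\var^2)$. There $\var'=-\var+O(\var^2)$ and $B(x',y)=a$. The next line is spanned by $x'$ and the vector
$$v-2a\,(Ax/\var+Ax'/\var'),$$
which is bounded. So $\rho\tau\rho$ is regular along $\mu$. Being symplectic, it is \'etale there, and it maps $\mu$ to itself. Thus $\rho\mu$ is $\tau$-invariant.
\end{proof}

\begin{lemma}\label{q4}
Let $\mu$ and $\mu'=\sigma^t\mu$, $t\geq2$, be divisors of $I$ that are neither $\tau$-invariant nor tangent to $\partial$. They cannot lie over $Y_{Q_1}$ and $Y_{Q_2}$ for real quadrics $Q_1,Q_2$.
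\end{lemma}

\begin{proof}
Suppose they do. Then $\Delta_0$ is a square on $Y_{Q_i}$. Restricting to the tangent lines at a general point of $Q_i$, we see that $B$ has rank at most two on the tangent hyperplanes of $Q_i$. There are two possibilities.

{\it Case 1: $\operatorname{rk}B=4$, and $Q_i$ is the tangent cone along a smooth conic $C_i\subset\bar Q=\pp^1\times\pp^1$.} Choose coordinates with $C_1=\{u=u'\}$, so that $\mu$ consists of the chords with $u(x_0)=u'(x_1)$. The regular glancing points of $\mu$ are the tangent lines along $C_1$. They are fixed by $\sigma$, so $C_2=C_1$.

Take short chords with increment $l(\dot u,\dot u')$. To first order in $l$,
$$(u-u')(x_t)=l\,(\dot u'+t(\dot u-\dot u')).$$
On $\mu'$ this must equal $l\dot u'$ for all directions, or $-l\dot u$ for all directions. Neither is possible.

{\it Case 2: $\operatorname{rk}B=3$ and $W(Q_i)=W(Q)$.} We work in the plane, with $\bar Q=\pp^1$. The successive reflection points $s_j$ are rational functions on the curve $\mu$. Let $\delta_j$ be their degrees. Since the preimage of $Y_{Q_i}$ splits, $\delta_0=\delta_1=\delta_t=\delta_{t+1}=1$.

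Let $\xi(s,s')$ be the chord through $s,s'$. The caustic parameter $\la=b(\xi,\xi)/\xi\cdot\xi$ is the same for all chords of an orbit. It is non-constant on $\mu$, as $\partial$ is not tangent to $\mu$. The binary form $s'\mapsto(b-\la q)(\xi(s_j,s'),\xi(s_j,s'))$ has roots $s_{j\pm1}$. Therefore
$$\delta_{j-1}+\delta_{j+1}=2\delta_j+\deg\la-z_j,$$
where $z_j$ counts the common zeros of its coefficients.

Common zeros come only from multiple base points of the pencil $b-\la q$. Since the pencil is real and $q\geq0$, there is either none, or one real double point, or two conjugate double points. The double points correspond to pairs $(s_*,\la_*)$ with a single value $\la_*$. Near such a pair the coefficients generate the ideal $(s-s_*,\la-\la_*)$. Hence $z_j\leq\deg\la$, and the sequence $\delta_j$ is convex. So $\delta_2=1$ and $z_1=\deg\la$.

In the three cases $z_1\leq0$, $1$, $2$ respectively. On the other hand, $\deg\la$ is $4$ minus the intersection number of $Q_1^*$ with a general member of the pencil at the base points. The conic $Q_1^*$ is real and meets $\{b=0\}$ with even multiplicities. So $\deg\la$ is even in the second case and equals $4$ in the third. In every case $z_1<\deg\la$, a contradiction.
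\end{proof}

\begin{proof}[Proof of Theorem \ref{quad}]
Let $S\neq Q$ be a mirror of $D$ that does not commute with $Q$. Let $\nu$ be a divisor over $Y_S$. By Lemma \ref{q1}, $\partial$ is not tangent to it.

Suppose the orbit of $\nu$ is finite. Let $F$ be a reduced equation of the image in $\Gr$ of the divisors in the orbit. Its cones at general points of $Q$ are invariant under reflection, so $F^2$ is an integral. By Lemma \ref{q2}, $\partial$ is tangent to $Y_S$, a contradiction.

So the places $\nu_j=\sigma^j\nu$ are distinct. By Lemma \ref{q3}, $D$ has odd order at finitely many of them, and $\nu_0$ is one. Let $j_-\leq j_+$ be the extreme such indices. Then $R$ has odd order at $\nu_{j_--p}$ and at $\nu_{j_++p}$. These places are not $\tau$-invariant, because $\tau$ interchanges $D\circ\sigma^p$ and $D\circ\sigma^{-p}$. So they are divisors over tangency divisors of factors of $R$. This contradicts Lemma \ref{q4}.
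\end{proof}

\section{Transcendental mirrors}

\subsection{Independence}

We write a ray as $y=p+tu$ with $p,u\in\uu^m$, and a mirror point on it as $x=(t,y)$. Then $\mcd_x$ is spanned by the derivations $D_i=\partial_{u_i}-t\partial_{p_i}$.

\begin{lemma}\label{indep}
Let $L\supset\cc(\ell)$ be a differential field and $x\in\ell$ a mirror point. If $x$ is algebraic over $L$, so is $F_x$. Otherwise the following hold.

a) The fields $L$ and $\bar F_x(v)$ are linearly disjoint over $\cc(\ell)$.

b) Let $N$ be an $L$-vector space with a flat connection and horizontal sections $N^\nabla$. Then the $\mcd_x$-horizontal elements of $N\otimes LF_x$ form the space $N^\nabla\otimes_\cc F_x$.
\end{lemma}

\begin{proof}
The first statement holds since $\bar L$ is differential. Let $t$ be transcendental over $L$. The field $L(t)$ has commuting derivations $\partial_0=\partial_t-\sum u_i\partial_{p_i}$, $\partial_{p_i}$ and $D_i$, dual to the coordinates $(x,u)$. Let $C\subset L(t)$ and $M\subset N\otimes L(t)$ be the kernels of the $D_i$. As usual, $M\otimes_CL(t)$ injects into $N\otimes L(t)$.

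For $\beta\in M$ form its Taylor series $T(z)\in M[[z_0,\dots,z_m]]$ in the coordinates $x$. The series $T(r,ru)=\beta(t+r)$ is rational in $r$. So its coefficients satisfy a linear recurrence over $L(t)$, hence one over $C(u)$. The $u_i$ are algebraically independent over $C$. Homogenizing the recurrence, we find that $T$ is rational in $z$.

The rational function $T(z-x)$ is killed by all derivations acting on its coefficients. So its normalized minimal denominator has coefficients in $\cc$, and its numerator has coefficients in $N^\nabla$. Setting $z=x$ gives $M=N^\nabla\otimes\cc(x)$. For $N=L$ we get $C=\cc(x)$.

Thus $L(t)$ is linearly disjoint over $\cc(x)$ from the $\mcd_x$-constants $\bar F_x$. This gives a). Statement b) follows by extension of constants.
\end{proof}

Applying a) to $\bar L$ shows that $LF_x$ is a regular extension of $L$.

For a differential field $L$ let $N_L$ be the space of K\"ahler forms vanishing on $\mathcal T$. The Lie derivative is a flat connection $\nabla$ on it. Define $N_x\subset\Omega^1_{F_x}$ in the same way. It consists of the contact forms: it is generated by $\alpha_x$ under Lie derivatives, has codimension $m$, and is $\mcd_x$-horizontal. We compare these spaces after extension of scalars. If $x$ is transcendental over $L$, then $N_{LF_x}=N_L\oplus N_x$.

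\begin{proposition}\label{trans}
Let $c$ be a chain from $\ell$ to $\ell'$ in which each point of a transcendental mirror is transcendental over the field of the preceding part. Let mirror points $x\in\ell$ and $x'\in\ell'$ be transcendental over $K(c)$, and let $x$ be algebraic over $K(c)F_{x'}$. Then:

1) $N_x=N_{x'}$;

2) there is an algebraic mirror $S^\flat$, not a quadric, such that $W(S^\flat)\supset W(x)$, $\gg(S^\flat)\subset\gg(x)$, and $D_{S^\flat}(\ell)$ is equivalent in $\cc(\ell)$ to an element of $\cc(\ell)\cap\cc(\ell')$.
\end{proposition}

\subsection{Proof of Statement 1)}

Put $L=\overline{K(c)}$, $\Lambda=\overline{\cc(\ell)}$ and $F=LF_xF_{x'}$. By Lemma \ref{indep}, $F$ is finite over $LF_x$ and over $LF_{x'}$. Hence $N_F=N_L\oplus N_x=N_L\oplus N_{x'}$. Let $P:N_x\to N_L\otimes F$ be the projection along $N_{x'}$. It is horizontal, so it suffices to prove that $P\alpha_x=0$.

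\medskip
{\bf The glancing place.} Put $s=\xi(1,u)$. The equation $s=0$ defines a place of $F_x(v)$ that is trivial on $F_x$. It is trivial on $\cc(\ell)$ as well. Otherwise the tangent lines would lie in an algebraic divisor. Its conormal would determine $x$, and the mirror would be algebraic.

Let $\Lambda_0$ be the residue field. Extend the place to $LF_x$, trivially on $L$ and with $L$ and $\Lambda_0$ free over $\cc(\ell)$. Let $\nu$ be any further extension to $F$, with ring $\mco$ and uniformizer $\pi$.

There is a derivation $\partial_s\in\mcd_x$ with $\partial_ss=1$ that is an $\mco$-combination of the $\partial/\partial\ell_i$. It lowers every nonzero order by exactly $\nu(s)$. The forms $P\alpha$, $\alpha\in N_x$, are horizontal along $\partial_s$. So {\it each $P\alpha$ vanishes or has order zero}, the order being measured in a basis of $N_L$.

\medskip
{\bf Claim 1.} {\it The place $\nu$ is nontrivial on $F_{x'}(v')$.}

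\begin{proof}
Let $\tau$ be the formal involution that interchanges the two close intersection points of the line with the mirror. It sends $x$ to $x+r(1,u)$, where $r=-2s/\II(v,v)+O(s^2)$, and acts on $F_x$ by Taylor's formula. It fixes $\ell$ and commutes with the $\partial/\partial\ell_i$. It extends to the completion of $F$, fixing $L$ and the residue field.

Suppose the claim is false. Then the ring $L[F_{x'}(v')]$ lies in $\mco$, and it is stable under the $\partial/\partial\ell_i$. For $f$ in this ring, all derivatives of $\tau f-f$ have positive order. Since $\partial_s$ lowers orders, $\tau f=f$. The point $x$ is algebraic over this ring, so $r$ is algebraic over $LF_x$.

But $r$ lies in the completion of $F_x(v)$, which is free from $L$ over $\cc(\ell)$. So $r$ is algebraic over $F_x(v)$. Thus the formal germ of the mirror at $x$ lies in an algebraic hypersurface over $F_x$. Derivations along the mirror preserve this germ, so they kill the normalized irreducible equation. The equation is then defined over $\cc$, a contradiction.
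\end{proof}

Write $\alpha_x=s\,dt+\zeta$, where $\zeta$ is a combination of the $d\ell_i$. Choose $w=\sum w_i\,\partial/\partial\ell_i$ with $i_w\omega(\ell)=\zeta$. The $w_i$ lie in $F_x(v)$ and are regular at $\nu$. For the edges of $c$ put $h_j=(v_j-v_{j-1})\cdot dx_j\in N_{x_j}$. Then $\omega(\ell')-\omega(\ell)=\sum dh_j$, and so
\begin{equation}\label{theta}
i_w\omega(\ell')=\zeta+\theta,\qquad\text{where }\theta=\sum_j\nabla_wh_j.
\end{equation}

{\bf Claim 2.} {\it $P\alpha_x+\theta$ vanishes modulo $\pi$.}

\begin{proof}
Take a derivation $\delta$ of $L$ over $\cc(\ell')$, and extend it to $F$ by zero on $F_{x'}(v')$. Such derivations separate the elements of $N_L$. For $\alpha\in N_x$ we have $\alpha(\delta)=(P\alpha)(\delta)\in\mco$. By (\ref{theta}), $(P\alpha_x+\theta)(\delta)=s\,\delta t$. So it suffices to show that $\delta\mco\subset\mco$.

Let $J$ be the fractional ideal generated by $1$ and $\delta\mco$. Modulo the $d\ell_i$ and $N_x$, the form $ds$ is a unit times $dt$. Hence $J$ is generated by $1$, $\delta s$ and $\delta\pi$. By Claim 1, $\delta$ kills an element of positive order. Logarithmic differentiation gives $\delta\pi\in\pi J$, and then $\delta s\in\pi J$. So $J=\mco+\pi J$, and $J=\mco$.
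\end{proof}

Claim 2 holds for every extension $\nu$. So it holds for the normalized trace of $P\alpha_x$ down to $LF_x$. By Lemma \ref{indep} b), this trace lies in $N_L^\nabla\otimes F_x$.

Reduce modulo $s$ and expand in a basis of $\Lambda\Lambda_0$ over $\Lambda$. The residue of $\theta$ becomes a combination of forms $\sum_j\nabla_{w'}h_j$. Here $w'$ is a $\Lambda$-combination of the $\partial/\partial\ell_i$, and each of these forms lies in the $\Lambda$-span of $N_L^\nabla$. Since $N_L=\bigoplus N_{x_j}$, so does each summand.

\medskip
{\bf Claim 3.} {\it For such $w'$ one has $\nabla_{w'}h_j=0$.}

\begin{proof}
We may assume that $x_j$ is transcendental. Let $L_j$ be the algebraic closure of the field of the preceding part of $c$. Consider the glancing place of $L_jF_{x_j}$, with uniformizer $s_j$, and measure orders in a basis of $N_{x_j}$.

The form $\nabla_{w'}h_j$ lies in a finite-dimensional $\Lambda$-subspace of $N_{x_j}\otimes L_jF_{x_j}$ that is stable under the $\partial/\partial\ell_i$. A $\Lambda$-basis of it is independent over $L$, because it lies in the $\Lambda$-span of horizontal sections. The derivation $\partial_{s_j}$ acts on this basis by a matrix without poles. So the basis has no poles, and its wedge product has order zero. Hence every nonzero element of the subspace has order zero.

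Now $h_j$ is a unit times $s_j\alpha_{x_j}$. Derivations of $\Lambda$ have at most simple poles at our place. Their polar parts move $x_j$ along the line, so they act nontrivially on $s_j$. If $w'$ has a pole, then $\nabla_{w'}h_j$ has order $-1$, which is impossible.

So $w'$ is regular. Then $w's_j$ is not a unit: otherwise the bracket of $w'$ with a derivation of $\Lambda$ having a pole would have a double pole. Thus $\nabla_{w'}h_j$ has positive order, and it vanishes.
\end{proof}

So $\theta$ vanishes modulo $\pi$, and by Claim 2 so does $P\alpha_x$. Therefore $P\alpha_x=0$. Statement 1) is proved. \qed

\subsection{The algebraic model}

The next lemma uses Campana's construction of quotients by chains of subvarieties \cite{Ca}.

\begin{lemma}\label{common}
Let $x,x'$ be transcendental mirror points with $N_x=N_{x'}$, and put $G=\bar F_x\cap\bar F_{x'}$. Then $N_x$ lies in the span of $dG$. The locus $\Phi\subset\cc^n$ of $x$ over $G$ has codimension at least two and is tangent to $\xi$. If $x$ and $x'$ lie on the same ray, then $x=x'$.
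\end{lemma}

\begin{proof}
Let $p_0,p_0'$ be tuples generating $\bar F_x,\bar F_{x'}$. In a large field choose $p_1,p_1',p_2,\dots$ in turn, each generic over the earlier ones, subject to the following condition. Every pair $(p_j,p_{j-1}')$ and $(p_j,p_j')$ is isomorphic to $(p_0,p_0')$ over $\cc$. All $p_j$ are then conjugate over $G$, and their spaces of contact forms $N(p_j)$ have the same span. So $p_j$ has transcendence degree at most $m$ over $p_0$.

The loci of $p_j$ over $p_0$ increase with $j$, so they stabilize at some $\Psi\ni p_0$. For large $j$ the locus of $p_j$ over $(p_0,p_0')$ lies in $\Psi$. It contains the locus over $(p_0,p_0',p_1)$, which also has dimension $\dim\Psi$. So it equals $\Psi$. By construction it is defined over $p_0'$. Hence $\Psi$ is defined over $G$, and $p_j$ is free from $p_0$ over $G$.

A derivation of $p_j$ over $G$ therefore extends by zero on $p_0$, and so it kills $N(p_j)$. This proves that $N_x$ lies in the span of $dG$, and that $\Phi$ is tangent to $\xi$. In particular $G\neq\cc$.

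If $\dim\Phi=m$, all derivations along the mirror would kill $G$, and $G$ would equal $\cc$. If $x\neq x'$ lie on one ray, then $\mcd_x+\mcd_{x'}=\mathcal T$ kills $G$, with the same conclusion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trans}, Statement 2)]
The variety $\Phi$ is the generic member of a family $\Phi_z$, $z\in M$, where $M$ is smooth and $\cc(M)\subset G$. The family covers $\cc^n$, since $x$ is transcendental.

Let $Z\subset M$ be the locus over $L$ of the generic point $z$. Apply Lemma \ref{indep} a) to $x$ and to $x'$. It shows that $Z$ is defined over $\cc(\ell)$ and over $\cc(\ell')$, hence over their intersection. Over $\cc(\ell)$ it is the variety of those $z$ for which $\Phi_z$ meets $\ell$.

Take a general complete intersection $T\subset M$ of high degree and of dimension $\operatorname{codim}\Phi-1\geq1$. Let $S^\flat$ be the hypersurface swept by the $\Phi_z$, $z\in T$. By a dimension count, a general point of $S^\flat$ lies on just one of them. A general line meeting $\Phi_z$ meets it once. So $\ell\cap S^\flat$ and $Z\cap T$ are isomorphic Galois sets. This gives the assertion on the discriminant.

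We may prescribe finitely many points of $T$, with tangent spaces. Since $\xi$ is tangent to $\Phi$, we can thus make $S^\flat$ pass through any finite general set of complex specializations of the contact element $(x,\xi)$. Choose enough of them to span $W(x)$, to cut out $\gg(x)$, and to lie on no quadric.
\end{proof}

\section{Galois groups of reduced chains}

All chains in this section have real mirrors. For a chain $c$ let $c_1$ be the chain without its first edge.

\begin{theorem}\label{galois}
Let $c=(\ell_0,\dots,\ell_k)$ be reduced.

{\bf (A)} If the first mirror is transcendental, then $x_1$ is transcendental over $K(c_1)$.

{\bf (B)} For every algebraic mirror $S$, the Galois group of $\ell_0\cap S$ over $K(c)$ is the full symmetric group, unless $S$ is a front mirror. In that case it is the stabilizer of a point.

{\bf (C)} Let $D$ be a product of discriminants of distinct algebraic mirrors, and let $D(\ell_0)\equiv g$ in $K(c)$ with $g\in\cc(\ell_k)$. Then each of these mirrors is a front quadric or commutes with all mirrors of $c$.

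If the last mirror is a cubic, (C) also holds for $g$ in the field of the last edge, with this edge excluded from the conclusion. We then call it the {\bf tail}.
\end{theorem}

We argue by induction on $k$, using the statements also for reversed chains. The case $k=0$ is clear.

\subsection{Proof of (A)}

Suppose $x=x_1$ is algebraic over $K(c_1)$. It is transcendental over $\cc(\ell_1)$, since a mirror point algebraic over $\cc(\ell_1)$ has transcendence degree $m$. Take the shortest initial part of $c_1$ over whose field $x$ is algebraic. It consists of a chain $c'$ and one more point $x'$, and Proposition \ref{trans} applies.

By (C), the mirror $S^\flat$ commutes with all mirrors of $c'$. Hence so does the mirror of $x$. Exchange $x$ past $c'$ to a point $y$. By Lemma \ref{exch}, $N_y=N_x=N_{x'}$. By Lemma \ref{common}, $y=x'$. So $c$ is not reduced, a contradiction. \qed

\subsection{Proof of (B)}

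Let $c'e$ be a reduced chain of length at most $k$, with last edge $e$. If $e$ is transcendental, $K(c'e)$ is a regular extension of $K(c')$, by (A). Otherwise let $d$ be the degree of its mirror $S_e$. By (B) the extension has degree $d$ or $d-1$, and its Galois closure has the full symmetric group. The degree is $d-1$ when $S_e$ is front for the reversal of $c'$; reducedness ensures that the new point is not the known one. Let $D_e$ be the discriminant of $S_e$ on the rays of $e$.

Such an extension has no intermediate fields. Therefore:
\begin{equation}\label{drop}
\text{\parbox{10.5cm}{\it if the Galois group of a normal extension drops on passing from $K(c')$ to $K(c'e)$, then the group over $K(c')$ maps onto the symmetric group of $e$. The resulting sign character is that of $\sqrt{D_e}$.}}
\end{equation}

\begin{lemma}\label{squares}
Consider reduced chains of length at most $k$.

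a) If $f\in\cc(\ell_0)$ is a square in $K(c)$, then $f$ is equivalent in $\cc(\ell_0)$ to a product of discriminants of front quadrics.

b) If $D_S(\ell_0)\equiv D_e$ in $K(c')$ and these are not squares, then $e$ is a front edge of $c'e$ on $S$.

c) Let $c$ begin with an edge $(\ell_0,y,\ell_1)$ on a cubic $S'$, and let $f\in\cc(\ell_0,y)$ be a square in $K(c)$. Then $f\equiv R(\ell_1)$ in $\cc(\ell_0,y)$. Here $R$ is a product of discriminants of front mirrors of $c_1$, each being a quadric or $S'$.
\end{lemma}

\begin{proof}
a) Let $c'e$ be the shortest initial part in whose field $f$ is a square. Then the step $e$ has degree two, and $f\equiv D_e$ in $K(c')$. By (C) for the reversal of $c'$, the mirror $S_e$ commutes with all mirrors of $c'$. So it does not occur in $c'$, and it is a front quadric. By Lemma \ref{transp}, $fD_{S_e}(\ell_0)$ is a square in $K(c')$. Now repeat.

b) As in a), the edge $e$ is front, and $D_S(\ell_0)D_{S_e}(\ell_0)$ is a square in $K(c')$. Apply a) and compare odd loci. The result is $S=S_e$.

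c) Argue as in a), using (C) with a tail. The mirror $S_e$ commutes with all mirrors between $y$ and $e$. Since the step has degree two, $S_e$ is a quadric or equals $S'$.
\end{proof}

Now write $c=c'e$. Suppose the group of $\ell_0\cap S$ drops at $e$. By (\ref{drop}) and Lemma \ref{squares} b), $e$ is a front edge on $S$. Then $S$ does not occur in $c'$, so the group over $K(c')$ is full. By Lemma \ref{transp}, $K(c)$ is obtained from $K(c')$ by adjoining one point of $\ell_0\cap S$. Conversely, a front edge $e$ on $S$ always causes this drop. This proves (B). \qed

\subsection{Descent of square classes}

Let $c$ be a reduced chain of length less than $k$, and $S'$ an algebraic mirror. Assume one of the following:

-- $S'$ is not front in $c$, and $K_0=\cc(\ell_0)$;

-- $c$ begins with a point $y\in S'$, and $K_0=\cc(\ell_0,y)$.

\noindent Assume that at least three points of $\ell_0\cap S'$ are not defined over $K_0$. Let $E_0/K_0$ be a Galois extension that contains the splitting field of $\ell_0\cap S'$, with a $2$-group as relative Galois group.

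\begin{lemma}\label{odd}
Let $f_1,\dots,f_r\in E_0^*$ be a family permuted by $\Gal(E_0/K_0)$, on which the elements of odd order generate a transitive group. If $f_1$ is equivalent in $K(c)E_0$ to an element of $K(c)$, then all $f_i$ are equivalent in $E_0$.
\end{lemma}

\begin{proof}
Put $E=E_0(\sqrt{f_1},\dots,\sqrt{f_r})$ and $H=\Gal(E/K_0)$. Follow the Galois group of $E$ along the chain. By (B) it always maps onto the symmetric group of the unknown points, and the kernel is a $2$-group.

Suppose it drops at a step $e$ of degree at least three. A normal $2$-subgroup of the symmetric group of $e$ consists of even permutations. So (\ref{drop}) gives $D_e\equiv D_{S'}(\ell_0)$, and these are not squares. By Lemma \ref{squares} b), $e$ is a front edge on $S'$, which our assumptions exclude.

So all drops have index two. Hence the group $H_c$ over $K(c)$ contains all elements of odd order. It follows that all $f_i$ are equivalent in $K(c)E_0$.

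Let $\phi\in\Gal(E/E_0)\subset\{\pm1\}^r$, and let $\gamma\in H$ have odd order. The commutator $\phi\cdot\gamma(\phi)$ lies in $H_c$ and fixes $E_0$, so it is a constant vector. The product of its $\gamma$-translates is trivial, so it is trivial itself. By transitivity, $\phi$ is constant.
\end{proof}

\subsection{Proof of (C)}

If $c$ is empty or consists of the tail, there is nothing to prove. Otherwise $g\in K(c_1)$. Let $S'$ be the first mirror.

Suppose each mirror of $D$ commutes with $S'$, or is a quadric equal to $S'$. By Lemma \ref{transp}, $D(\ell_1)\equiv g$ in $K(c)$. So $D(\ell_1)$ or $(DD_{S'})(\ell_1)$ is equivalent to $g$ in $K(c_1)$, and we conclude by induction.

Now suppose that some mirror of $D$ is not of this kind. We derive a contradiction.

\medskip
{\it Case 1: $S'$ is transcendental.} By (A) and Lemma \ref{indep}, $D(\ell_0)$ is equivalent in $F_{x_1}(v_1)$ to an element of $\cc(\ell_1)$. The odd loci of these two functions form a reflected pair. This contradicts Theorem \ref{berger}.

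\medskip
{\it Case 2: $S'$ is a quadric.} Move front edges on $S'$ to the beginning, repeatedly, until $c$ consists of $p$ edges on $S'$ and a chain $c_*$ for which $S'$ is not front. Still $g\in K(c_*)$. By (B), $K(c)=K(c_*)(a)$ is a quadratic extension. Taking the norm, we find that $(D\circ\sigma^p)(D\circ\sigma^{-p})$ is a square in $K(c_*)$. Lemma \ref{squares} a) and Theorem \ref{quad} give a contradiction.

\medskip
In the remaining cases $S'$ is algebraic of degree $d\geq3$. Put $D'=D_{S'}$. Denote the points of $\ell_1\cap S'$ by $z_1=x_1,z_2,\dots,z_d$, and put $D_i=D(\rho_{z_i}\ell_1)$.

If $S'$ is front in $c_1$, move that edge to the beginning of $c_1$ and call its point $y$. Let $c_2$ be the rest of $c_1$, starting at $\ell_2=\rho_y\ell_1$. Then $g\in K(c_2)$, unless the edge $y$ was the tail.

\medskip
{\it Case 3: $d\geq4$, or there is no $y$.} Apply Lemma \ref{odd} to $c_1$. It shows that $D_1D_2$ is a square in the splitting field of $\ell_1\cap S'$. Hence for all $i\neq j$
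\begin{equation}\label{eps}
D_iD_j\equiv D'(\ell_1)^\epsilon\quad\text{in }\cc(\ell_1,z_i,z_j),
\end{equation}
where $\epsilon\in\{0,1\}$. For $d=3$ we may take $\epsilon=0$. So far we have used only that $g\in K(c_1)$.

Let $Y$ be the odd locus of $D$, and $Y'$ the union of the neighbors of its components. Take a component of $Y'$ along which $D'^\epsilon$ has even order. By (\ref{eps}), all its neighbors lie in $Y$.

If $\epsilon=0$, the pair $(Y,Y')$ is therefore reflected, contrary to Theorem \ref{berger}. If $D=D'$, the pair $(Y\cup Y',Y\cup Y')$ is reflected for either $\epsilon$, contrary to Theorem \ref{berger} 1).

Let $\epsilon=1$, so $d\geq4$. If there is no $y$, then $D_1\equiv g\equiv D_2$ in $K(c_1)(z_1,z_2)$. So $D'(\ell_1)$ is a square there, contrary to (B).

If $y$ exists, (\ref{eps}) gives $D'(\ell_1)\equiv gD(\ell_2)$ in $K(c)$. The same holds in $K(c_1)$, since $K(c)/K(c_1)$ has no quadratic subextension. The right side lies in $K(c_2)$. This is the situation $D=D'$ just excluded, now for the chain $c_1$.

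\medskip
{\it Case 4: $d=3$ and $y=z_3$ exists.} The norm $D_1D_2\in\cc(\ell_1,y)$ is a square in $K(c_1)$. By Lemma \ref{squares} c),
\begin{equation}\label{cub}
D_1D_2\equiv R(\ell_2)\quad\text{in }\cc(\ell_1,y).
\end{equation}
Let $\hat D$ be the product of the factors of $D$ that do not commute with $S'$. By Lemma \ref{transp}, (\ref{cub}) also holds for $\hat D$. Therefore
$$(\hat DR)(\rho_y\ell_1)\equiv\Nm\hat D(\ell_1).$$
The odd loci of the two sides form a reflected pair. By Theorem \ref{berger}, every mirror occurring in $\hat DR$ to an odd power commutes with $S'$. So all factors of $\hat D$ occur in $R$.

Suppose $S'$ occurs in $R$. The other factors of $R$ are then quadrics commuting with $S'$, so $\hat D=D'$. By Lemma \ref{transp}, $\Nm D'$ is equivalent to a product of discriminants of quadrics. This contradicts Lemma \ref{flex}.

So $R$ is a product of discriminants of quadrics, and one of them is a front mirror of $c_2$ not commuting with $S'$. Then $S'$ is not front in $c_2$. Also the edge $y$ was not the tail, since a front tail commutes with all the other mirrors of $c_1$. Thus $g\in K(c_2)$.

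Consider the six paths from $\ell_2$ formed by reflections at two distinct consecutive points of $S'$. One of them ends at $\ell_0$. Let $E_0$ be their field of definition. By Lemma \ref{flex}, the inertia along $Y^\dagger$ interchanges exactly one of the three pairs of paths. So $\Gal(E_0/\cc(\ell_2))$ is the full wreath product of the symmetric groups on two and three letters. Its elements of odd order generate a group transitive on the six paths.

Apply Lemma \ref{odd} to $c_2$ and to the values of $D$ at the ends of the paths. It shows that $D_1D_2$ is a square in $E_0$. By (\ref{cub}), so is $R(\ell_2)$.

The quadratic subfields of $E_0$ correspond to $D'$, $\Nm D'$ and their product. Each of their odd loci contains $Y_{S'}$ or $Y^\dagger$. The odd locus of $R$ is nonempty and contains neither. This contradiction proves (C), and completes the proof of Theorem \ref{galois}. \qed

\subsection{Proof of Theorem \ref{rel}}

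Perform exchanges and cancellations until the chain is reduced. Its end rays do not change, so $\ell_0\in X(\cc(\ell_k))$.

Let $S$ be a general quartic. Then $W(S)=V^*$ and $\gg(S)=0$, so $S$ commutes with no mirror. Since $D_S(\ell_0)\in\cc(\ell_k)$, statement (C) shows that the reduced chain is empty. \qed

\section{Applications to real billiards}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose the set has positive measure. Near a transversal trajectory the reflection points and the reflected lines are smooth functions of the initial line. Countably many such neighborhoods cover all trajectories. So on one of them the composition $f$ of the reflections has a set of fixed points of positive measure.

Take a Lebesgue density point of this set. A smooth function whose zero set has density one at a point has zero Taylor series there. So the Taylor series of $f$ is the identity. The Taylor series of the lines and reflection points form a chain over $\rr[[t_1,\dots,t_{2m}]]$ with $\ell_k=\ell_0$. Its mirrors are real, and some may be flat.

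A flat mirror gives a constant real isometry. Delete its edge and apply this isometry to the rest of the chain. After all flat mirrors are removed, we have a chain from $\ell_0$ to $g\ell_0$, where $g$ is a constant isometry. Its transport is the original transport followed by $g$.

By Theorem \ref{rel} this chain reduces to the empty one. So $g$ fixes a generic oriented line, and $g$ is the identity. Exchanges and cancellations preserve the transport. Hence the original transport is the identity of $\ell_0$.

Now set $t=0$, and put $l_j=|x_{j+1}-x_j|$. The transport sends $x_1$ to $x_k-(l_1+\dots+l_{k-1})v_0$. Therefore
$$x_k-x_1=(l_1+\dots+l_{k-1})\,v_0.$$
This is the equality case of the triangle inequality, so all segments have direction $v_0$. That is impossible, since the first reflection is transversal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The trajectories that hit a singular point of the boundary, or touch the boundary, have measure zero. Every other periodic orbit, and every other ray of invisibility that meets the body, returns to its initial oriented line after finitely many transversal reflections. There are countably many finite sequences of smooth boundary pieces. So Statements 1) and 2) follow from Theorem \ref{main}.

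Ivrii's theorem \cite{Iv} states that the formula in Statement 3) holds for a smooth bounded domain whenever its periodic billiard orbits have measure zero. Thus 3) follows from 1).
\end{proof}

\begin{thebibliography}{PPR}
\bibitem[BZ]{BZ} Yu.~Baryshnikov, V.~Zharnitsky, Sub-Riemannian geometry and periodic orbits in classical billiards, Math. Res. Lett. 13 (2006).
\bibitem[Be]{Be} M.~Berger, Seules les quadriques admettent des caustiques, Bull. Soc. Math. France 123 (1995).
\bibitem[BM]{BM} M.~Bialy, A.~Mironov, Angular billiard and algebraic Birkhoff conjecture, Adv. Math. 313 (2017).
\bibitem[Ca]{Ca} F.~Campana, Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact, Invent. Math. 63 (1981).
\bibitem[DR]{DR} V.~Dragovi\'c, M.~Radnovi\'c, Bicentennial of the Great Poncelet Theorem (1813--2013): current advances, arXiv:1212.6867.
\bibitem[Fi]{Fi} C.~Fierobe, Examples of projective billiards with open sets of periodic orbits, Discrete Contin. Dyn. Syst. 44 (2024).
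\bibitem[G1]{G1} A.~Glutsyuk, On quadrilateral orbits in complex algebraic planar billiards, Moscow Math. J. 14 (2014).
\bibitem[G2]{G2} A.~Glutsyuk, On 4-reflective complex analytic planar billiards, arXiv:1405.5990.
\bibitem[G3]{G3} A.~Glutsyuk, On commuting billiards in higher-dimensional spaces of constant curvature, arXiv:1807.10567.
\bibitem[G4]{G4} A.~Glutsyuk, On polynomially integrable Birkhoff billiards on surfaces of constant curvature, J. Eur. Math. Soc. 23 (2021); arXiv:1706.04030, Subsection 1.2.
\bibitem[GK]{GK} A.~Glutsyuk, Yu.~Kudryashov, No planar billiard possesses an open set of quadrilateral trajectories, J. Mod. Dyn. 6 (2012).
\bibitem[Go]{Go} J.~L.~Gonz\'alez, Reflective projective billiards in the plane: odd periods, period five, and metric rigidity, arXiv:2609.28817.
\bibitem[Iv]{Iv} V.~Ivrii, Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary, Funct. Anal. Appl. 14 (1980).
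\bibitem[Kr]{Kr} D.~Krej\v ci\v r\'\i k, Spectral geometry: old questions and new answers, arXiv:2609.28602.
\bibitem[LR]{LR} J.~M.~Landsberg, C.~Robles, Fubini's theorem in codimension two, arXiv:math/0509227.
\bibitem[Me]{Me} R.~Melrose, Equivalence of glancing hypersurfaces, Invent. Math. 37 (1976).
\bibitem[PPR]{PPR} D.~Pavlov, G.~Pogudin, Yu.~Razmyslov, From algebra to analysis: new proofs of theorems by Ritt and Seidenberg, Proc. Amer. Math. Soc. 150 (2022).
\bibitem[PS]{PS} V.~Petkov, L.~Stojanov, On the number of periodic reflecting rays in generic domains, Ergodic Theory Dynam. Systems 8 (1988).
\bibitem[Pl]{Pl} A.~Plakhov, Exterior billiards, Springer, 2012.
\bibitem[Ry]{Ry} M.~Rychlik, Periodic points of the billiard ball map in a convex domain, J. Differential Geom. 30 (1989).
\bibitem[SV]{SV} Yu.~Safarov, D.~Vassiliev, The asymptotic distribution of eigenvalues of partial differential operators, AMS, 1997.
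\bibitem[St]{St} L.~Stojanov, Note on the periodic points of the billiard, J. Differential Geom. 34 (1991).
\bibitem[Ta]{Ta} S.~Tabachnikov, Geometry and billiards, AMS, 2005.
\bibitem[Vi]{Vi} O.~Viro, Defining relations for reflections. I, arXiv:1405.1460.
\bibitem[Vo]{Vo} Ya.~Vorobets, On the measure of the set of periodic points of a billiard, Math. Notes 55 (1994).
\bibitem[We]{We} H.~Weyl, \"Uber die Randwertaufgabe der Strahlungstheorie und asymptotische Spektralgesetze, J. Reine Angew. Math. 143 (1913).
\bibitem[Wo]{Wo} M.~Wojtkowski, Two applications of Jacobi fields to the billiard ball problem, J. Differential Geom. 40 (1994).
\end{thebibliography}
\end{document}
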